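\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=3pt,topsep=5pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Priority Facility Location:\\A Calibrated Scan and Two Approximation Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In priority facility location, a client may use only those facilities whose
service level meets its requirement. The best known guarantee is about $1.853$,
with or without outliers. The known hardness is the constant
$\gamma=1.463\ldots$ inherited from ordinary facility location. We give a
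randomized $(3/2+\eps)$-approximation that serves exactly a prescribed number
of clients, for arbitrary opening costs and any number of levels. When all
clients must be served, or may be rejected at individual penalties, we obtain
$\gamma+\eps$. This settles the approximability of those two problems.

Both algorithms round a linear program in one scan from high levels to low
levels. A facility opens at a rate proportional to a power of its distance from
the open set, calibrated so that its opening probability is a fixed multiple
of its LP weight. A certificate for a single client bounds the connection cost,
whatever happens elsewhere in the scan. To meet a quota, we select clients
through independent coins that also drive the scan, and we find the right price
for an outlier by interpolating between calibrations. All proofs can be checked
by hand.
\end{abstract}

\section{Introduction}
Priority facility location models services of different grades. Each facility
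has an opening cost and a level, each client has a required level, and a
connection is legal when the facility's level is high enough. In the version
with outliers we are also given a quota $p$. We must open facilities and legally
connect $p$ clients at minimum total cost.

Without priorities or outliers, the approximability of facility location is now
known. Let $\gamma=1.463\ldots$ be the solution of
\[
 \gamma=1+2e^{-\gamma}.
\]
Every factor below $\gamma$ is NP-hard~\cite{GK,Vygen}, and recent work attains
$\gamma$~\cite{OpenAI,HMM}. With priorities, the best guarantees still come from
a primal-dual $3$-approximation followed by greedy augmentation. This gives
$1.8526$ for full service~\cite{LWW}, and Luo~\cite{Luo} recently extended it to
exact quotas with a factor below $1.853$. How much of the distance from $1.463$
to $1.853$ is caused by the priorities?

Two difficulties stand in the way. First, a client whose own facilities stay
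closed is normally sent to a facility opened for a neighbor. With priorities,
that facility may have too low a level. Processing facilities by level makes
such connections legal, but gives up the freedom to process small distances
first. Second, a rounding in which later decisions depend on earlier ones
usually controls only the expected number of clients served. One early decision
can change many later ones, so this number need not be concentrated.

We show that priorities cost nothing for full service, and that priorities
together with an exact quota cost at most $3/2-\gamma<0.037$ in the
approximation factor.

\subsection{Results}
Facilities and $n$ clients lie in a common metric $d$. Facility $i$ has opening
cost $f_i\ge0$ and level $s_i$. It is \emph{eligible} for a client $j$ with
requirement $s_j$ if $s_i\ge s_j$. Several facilities may share a location, there
are no capacities, and the number of levels is part of the input. In the
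\emph{penalty} version, client $j$ may be left unserved at cost
$\pi_j\in[0,\infty]$. Full service is the case in which every $\pi_j$ is infinite.

\begin{theorem}[Two priority guarantees]\label{thm:results}
For every fixed $\eps>0$, there are randomized polynomial-time algorithms with
the following approximation factors.
\begin{enumerate}
\item $3/2+\eps$ for priority facility location with outliers, connecting exactly
$p$ clients.
\item $\gamma+\eps$ for priority facility location with full service or with
arbitrary penalties.
\end{enumerate}
On feasible instances the output is always feasible, and its cost meets the
bound with high probability.
\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{@{}lccc@{}}
\toprule
Priority model & Earlier guarantee & This paper & Hardness~\cite{GK,Vygen}\\
\midrule
Exact quota & $<1.853$~\cite{Luo} & $3/2+\eps$ & $\gamma-\eps$\\
Full service & $1.8526$~\cite{LWW} & $\gamma+\eps$ & $\gamma-\eps$\\
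Penalties & $1.8526$~\cite{WXW} & $\gamma+\eps$ & $\gamma-\eps$\\
\bottomrule
\end{tabular}
\caption{Guarantees for arbitrary opening costs and any number of levels,
with $\gamma=1.463\ldots$.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} lists the earlier bounds. Each problem contains ordinary
metric facility location, so the second factor is optimal unless
$\mathrm{NP}\subseteq\mathrm{BPP}$. We do not determine the threshold for exact
quotas: it lies between $\gamma$ and $3/2$. Our algorithms are randomized,
whereas Luo's is deterministic.

\subsection{The rounding mechanism}
We solve an LP whose variables are stars, each consisting of a facility and a
set of clients. We then scan the stars by nonincreasing level. Every facility
that is open when a star is reached is eligible for all clients of that star.

\paragraph{Calibrate the opening rates.}
A star at distance $D$ from the open set opens with probability
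$1-\exp(-t\min\{D,K\}^q)$. The exponent $q$ and the cap $K$ are common to all
stars. The rate $t$ is fixed before the final run, so that a star of LP weight
$y$ opens with overall probability $\alpha y$, where $\alpha$ is the target
factor. This bounds the opening cost. It also directs the opening probability
toward the runs in which the star is far from help.

\paragraph{Let each client bid.}
For the analysis, a client chooses a bid $m$ and pays $m-c$ whenever one of its
stars at distance $c\le m$ opens. Its first such opening makes connection cost
plus payment at most $m$. Further openings add an expected amount that we bound
by a quantity $G(m)$. We choose $m$ so that $G(m)$ is close to $(\alpha-1)m$.
A client that has no opening must either have a nearby backup or have survived
very high opening rates. Comparing these cases gives
\begin{equation}\label{eq:intro}
 \E[\text{connection cost}+\text{payments}]\le\alpha m.
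\end{equation}
For a fully served client with LP connection cost $C$, calibration makes the
expected payments at least $\alpha(m-C)$. The bid cancels and leaves $\alpha C$.

\paragraph{Select clients independently of the scan.}
Call a star \emph{hit} if its coin would open it at distance $K$. Hits are
independent, however the openings interact. For the quota problem we select the
clients that belong to a hit star. Their number is concentrated, and each has an
eligible open facility nearby. If $K$ is proportional to the price $\lambda$ of
an outlier, a version of~\eqref{eq:intro} holds with $\alpha=3/2$. It remains to
find a price and a calibration that select slightly more than $p$ clients in
expectation. We do this by bisecting one rate at a time.

\subsection{Related work and the resulting contribution}
\paragraph{Priority connections.}
Ravi and Sinha~\cite{RS} introduced priority facility location, and
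Mahdian~\cite{Mahdian} gave a $3$-approximation. Greedy augmentation lowers the
factor to $1.8526$, also with penalties~\cite{LWW,WXW}. With outliers, Luo, Han,
Shuai, and Wang~\cite{LHSW} obtained $3$. Luo~\cite{Luo} then showed how to carry
greedy augmentation over to exact quotas. We take the processing by level from
this line of work. We replace the primal-dual solution and its augmentation by
a single rounding.

\paragraph{Sampling by distance.}
Opening a facility with probability that grows with its distance from the open
set is the idea of Meyerson's online algorithm~\cite{Meyerson} and of
$k$-means++~\cite{AV}. Byrka et al.~\cite{BGH} round facility LPs by an iterative
process that preserves marginals, and Lattanzi, Panigrahi, and
Svensson~\cite{LPS} study online rounding. Hajiaghayi, Mahdian, and
Mirrokni~\cite{HMM} attain $\gamma$ for ordinary facility location, following
OpenAI's tight approximation for $k$-median~\cite{OpenAI}. Their theorem concerns
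unrestricted metric connections, and our proofs do not use it.

\paragraph{Exact quotas.}
Guessing expensive facilities goes back to Charikar, Khuller, Mount, and
Narasimhan~\cite{CKMN} and is central to~\cite{Luo}. Our restriction to cheap
stars follows the sparsification of Li and Svensson~\cite{LS} and of
Krishnaswamy, Li, and Sandeep~\cite{KLS}. Ahmadian et al.~\cite{ANSW} and
Cohen-Addad et al.~\cite{CGLSS} meet a cardinality constraint by walking between
solutions of a Lagrangian relaxation. We walk between vectors of rates. A small
change in one rate changes the distribution of the scan only slightly, even
though it can change an individual run completely.

\paragraph{Organization.}
Section~\ref{sec:scan} defines the scan and proves the client certificate.
Section~\ref{sec:full} treats full service and penalties, and
Section~\ref{sec:quota} treats exact quotas. The appendices contain the selection
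inequality, the search for the price, and the bit complexity.

\section{A client certificate for calibrated scans}\label{sec:scan}
Fix a small $\delta>0$ and put $c_{ij}=\delta+d(i,j)$ for eligible pairs. This
shift adds at most $n\delta$ to the cost of a solution. A \emph{star}
$\sigma=(i,J)$ is a facility together with a nonempty set of clients for which
it is eligible. Its cost is $f_i+\sum_{j\in J}c_{ij}$. Given a family of stars and
finite penalties, the \emph{star LP} is
\begin{equation}\label{eq:lp}
 \min\ \sum_\sigma\operatorname{cost}(\sigma)\,y_\sigma+\sum_j\pi_j(1-Y_j)
 \quad\text{subject to}\quad
 Y_j:=\sum_{\sigma\ni j}y_\sigma\le1,\quad y\ge0.
\end{equation}
Write $C_j$ for the connection cost of client $j$ in an LP solution. A basic
solution uses at most $n$ stars.

\paragraph{The scan.}
List the stars of a solution by nonincreasing level, breaking ties by a fixed
order on all stars. Replace each by three copies with a third of its weight.
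Denote the resulting stars by $(i_k,J_k)$ and their weights by $y_k\le1/3$, for
$k=1,\dots,N$.

Fix an exponent $q\ge1$, a cap $K\ge\delta$, and rates
$t_k\in[0,\delta^{-q}]$. Draw independent \emph{thresholds} $R_k$ with
$\Pr[R_k>r]=\exp(-t_kr^q)$. Start with $S=\varnothing$. At step $k$, let
\[
 D_k=\delta+d(i_k,S),
\]
which is infinite if $S$ is empty. Star $k$ \emph{opens} if $R_k<\min\{D_k,K\}$,
and then $i_k$ is added to $S$. We charge $f_{i_k}$ for every opening, even if
the facility is already open. At the end, let $b_j$ be the least $c_{ij}$ over
the eligible facilities $i\in S$.

The rates are \emph{$(\alpha,\zeta)$-calibrated} if
$|\Pr[k\text{ opens}]-\alpha y_k|\le\zeta$ for every $k$. We always have
$\alpha\le3/2$.

\begin{lemma}[Calibration]\label{lem:calibration}
Given $t_1,\dots,t_{k-1}$, the probability that $k$ opens is nondecreasing in
$t_k$. A value of $t_k$ that makes it $\alpha y_k\pm\zeta$ can be found with high
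probability, in time polynomial in the input size, $K/\delta$, and $1/\zeta$.
Changing one rate by $\tau$ changes the distribution of the opening decisions by
at most $K^q\tau$ in total variation.
\end{lemma}
\begin{proof}
The probability is $\E[1-\exp(-t_k\min\{D_k,K\}^q)]$, and the distribution of
$D_k$ depends only on earlier rates. This function of $t_k$ is nondecreasing and
$K^q$-Lipschitz. It is zero at zero and at least $1-1/e>\alpha y_k$ at
$\delta^{-q}$. Estimate it on a grid of spacing $\zeta/(4K^q)$ by simulating the
first $k-1$ steps. By Hoeffding's inequality, polynomially many simulations
suffice. For the last claim, couple the two scans. Given the past, their
decisions at the altered step differ with probability at most $K^q\tau$.
\end{proof}

\paragraph{One client's view.}
Fix a client $j$ and write $c_k=c_{i_kj}$ when $j\in J_k$. We call these the
stars of $j$. The metric and the levels enter the analysis only through the next
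lemma.

\begin{lemma}[Two distance bounds]\label{lem:distance}
If $k$ is a star of $j$, then $b_j\le c_k+D_k$. If an earlier star $k'$ of $j$
has opened, then $D_k\le c_{k'}+c_k$.
\end{lemma}
\begin{proof}
Every facility open before step $k$ has level at least $s_{i_k}\ge s_j$, so it
is eligible for $j$. Both bounds now follow from the triangle inequality.
\end{proof}

The lemma, and with it Theorem~\ref{thm:results}, also holds for connection costs
$d(i,j)+h_{ij}$, where each $h_{ij}\in[0,\infty]$ is nondecreasing along one
given order of the facilities. One scans in that order. This covers, for
example, graded surcharges for service below the required level.

Fix a \emph{bid} $m>0$. A star of $j$ is \emph{near} if $c_k\le m$. For near
stars define
\[
 G_k=t_k\max_{c_k\le r\le m}(m-r)(2r)^q,\qquad
 G=G(m)=\sum_{k\text{ near}}G_k,\qquad
 \Pi=\sum_{k\text{ near, opens}}(m-c_k).
\]
The function $G(m)$ is deterministic and continuous, and it vanishes for
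$m\le\delta$. If the rates are $(\alpha,\zeta)$-calibrated, the payment $\Pi$
satisfies
\begin{equation}\label{eq:payment}
 \E\,\Pi\ge\alpha\sum_{k:\,j\in J_k}y_k(m-c_k)_+-\zeta Nm
 \ge\alpha(mY_j-C_j)-\zeta Nm.
\end{equation}

Fix also a truncation level $B\ge m$, and condition on the thresholds of all stars
that are not near. The \emph{quiet run} is the scan in which no near star opens.
It is determined by the conditioning. Let $D_k^0$ be its distances and put
\[
 \ell_k=t_k\min\{D_k^0,K\}^q,\qquad
 \Lambda=\sum_{k\text{ near}}\ell_k,\qquad
 \beta=\max\Bigl\{m,\ \min\bigl\{B,\ \min_{k\text{ near}}(c_k+D_k^0)\bigr\}\Bigr\}.
\]
Finally, let $\varphi(u)=(e^u-1)/u$, with $\varphi(0)=1$.

\begin{theorem}[Client certificate]\label{thm:certificate}
Under this conditioning, the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item If no earlier near star has opened, the near star $k$ opens with
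probability $1-e^{-\ell_k}$. If no near star opens, then $\min\{b_j,B\}\le\beta$.
If $\beta>m$, then $D_k^0\ge\beta-c_k$ for every near $k$.
\item Given any history in which $k$ is the first near star to open, the
expectation of $b_j+\Pi$ is at most $m+\sum_{k'>k}G_{k'}$.
\item If $\kappa\ge0$ and $\ell_k\ge\kappa G_k$ for all near $k$, then
\begin{equation}\label{eq:certificate}
 \E\bigl[(b_j+\Pi)\one_{\text{a near star opens}}\bigr]+\beta e^{-\Lambda}
 \le m+G+e^{-\Lambda}\bigl(\beta-m-G\varphi(\kappa G)\bigr).
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows from the definitions and Lemma~\ref{lem:distance}.

For (ii), let $c$ be the least distance of a near star opened so far, and follow
the sum of $c$ and the payments made so far. It equals $m$ just after the first
opening, and its final value is at least $b_j+\Pi$. Consider a later near star
$k'$, and put $r=\max\{c,c_{k'}\}\in[c_{k'},m]$. If it opens, the sum increases by
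\[
 (m-c_{k'})-(c-c_{k'})_+=m-r.
\]
Lemma~\ref{lem:distance} gives $D_{k'}\le2r$, so it opens with probability at most
$t_{k'}(2r)^q$. The expected increase is at most $G_{k'}$.

For (iii), write $\Lambda_{<k}=\sum_{k'<k}\ell_{k'}$. By (i) and (ii), the left
side of~\eqref{eq:certificate} is at most
\[
 m(1-e^{-\Lambda})+\sum_kG_k\bigl(1-e^{-\Lambda_{<k}}\bigr)+\beta e^{-\Lambda}.
\]
Since $\Lambda-\Lambda_{<k}\ge\kappa\sum_{k'\ge k}G_{k'}$, we have
\[
 \sum_kG_ke^{-\Lambda_{<k}}
 \ge e^{-\Lambda}\sum_kG_k\exp\Bigl(\kappa\sum_{k'\ge k}G_{k'}\Bigr)
 \ge e^{-\Lambda}\int_0^Ge^{\kappa s}\,ds=e^{-\Lambda}G\varphi(\kappa G).
 \qedhere
\]
\end{proof}

The two applications use the certificate with different parameters.
\begin{center}
\begin{tabular}{@{}lccc@{}}
\toprule
Model & Factor $\alpha$ & Exponent $q$ & Cap $K$\\
\midrule
Full service and penalties & $\gamma$ & $2/(3\gamma-3)=1.439\ldots$ & largest penalty\\
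Exact quota & $3/2$ & $4/3$ & $1.65\lambda$\\
\bottomrule
\end{tabular}
\end{center}

\section{Full service and penalties: reaching the threshold}\label{sec:full}
Put $h=\gamma-1$, so that $he^\gamma=2$, and take $q=2/(3h)$. This exponent is
chosen to make the following inequality hold. With the right bid, the inequality
shows that the last term of~\eqref{eq:certificate} is never positive.

\begin{lemma}\label{lem:tight}
For $0<w<1$ and $u>0$, we have $2(1-w)(uw/h)^{1/q}\le w+h\varphi(u)$.
\end{lemma}
\begin{proof}
Regard
\[
 F=\ln\bigl(w+h\varphi(u)\bigr)-\ln\bigl(2(1-w)\bigr)-\tfrac1q\ln(uw/h)
\]
as a function of $(\ln w,\ln u)$. The first term is the logarithm of a positive
combination of exponentials of linear functions, so it is convex. The second
term is convex and the third is linear.

At $w=h/\gamma$ and $u=\gamma$, we have $w+h\varphi(u)=2/\gamma$,
$1-w=1/\gamma$, and $uw=h$. Hence $F=0$ there. Using
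$u\varphi'(u)=e^u-\varphi(u)$, the two partial derivatives at this point are
\[
 \frac h2+h-\frac1q=0
 \qquad\text{and}\qquad
 \frac h2\bigl(\gamma e^\gamma-e^\gamma+1\bigr)-\frac1q=h+\frac h2-\frac1q=0.
\]
The point is therefore a global minimum.
\end{proof}

\begin{lemma}[One client with a penalty]\label{lem:penalty}
If the rates are $(\gamma,\zeta)$-calibrated and $\pi_j\le K$, then
\[
 \E\min\{b_j,\pi_j\}\le\gamma C_j+\pi_j(1-Y_j)+\zeta N\pi_j.
\]
\end{lemma}
\begin{proof}
Assume $\pi_j>0$ and take $B=\pi_j$. We find a bid $m\le\pi_j/\gamma$ with
\begin{equation}\label{eq:bid}
 \E\bigl[\min\{b_j,\pi_j\}+\Pi\bigr]\le\gamma m.
\end{equation}
Subtracting~\eqref{eq:payment} then proves the lemma.

If $G(\pi_j/\gamma)\le h\pi_j/\gamma$, take $m=\pi_j/\gamma$. Given that a near
star opens, the expectation in~\eqref{eq:bid} is at most $m+G\le\gamma m$.
Otherwise it is at most $\pi_j=\gamma m$.

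In the remaining case, continuity gives $m<\pi_j/\gamma$ with $G(m)=hm$. Scale
distances so that $m=1$. By~\eqref{eq:certificate}, it suffices to find an
admissible $\kappa$ with $\beta-1\le h\varphi(\kappa h)$. For $\beta=1$ take
$\kappa=0$. For $\beta>1$ take
\[
 \kappa=\min_{0<r<1}\frac{(\beta-r)^q}{(1-r)(2r)^q}.
\]
Since $\beta\le K$, we have $\ell_k\ge t_k(\beta-c_k)^q$. The maximum defining
$G_k$ is attained at a point $r\ge c_k$, so $\ell_k\ge\kappa G_k$. Now let $r$
attain the minimum defining $\kappa$, and put $w=1-r$ and $u=\kappa h$.
Lemma~\ref{lem:tight} gives
\[
 \beta-r=2r(uw/h)^{1/q}\le1-r+h\varphi(u),
\]
which is the required bound.
\end{proof}

\begin{theorem}\label{thm:full}
Priority facility location with arbitrary penalties has a randomized
polynomial-time $(\gamma+\eps)$-approximation.
\end{theorem}
\begin{proof}
Replace $\pi_j$ by the smaller of $\pi_j$ and the least $f_i+d(i,j)$ over
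eligible $i$. This does not increase the optimum. A client that pays the reduced
penalty can instead be served, or rejected, at no greater cost. Let
$K=\max_j\pi_j$. Then $K\le\OPT\le nK$, and we may assume $K>0$.

Take $\delta=\eps K/n$ and find a basic optimum of~\eqref{eq:lp} over all stars.
Its value $\mathrm{LP}$ is at most $(1+\eps)\OPT$. It has $N\le3n$, and every star
in its support costs at most $nK$. Calibrate the rates with $\alpha=\gamma$ and
$\zeta=\eps/(6n^2)$, and run the scan. Calibration bounds the opening cost and
Lemma~\ref{lem:penalty} bounds each client's cost, so
\[
 \E\Bigl[f(S)+\sum_j\min\{b_j,\pi_j\}\Bigr]
 \le\gamma\,\mathrm{LP}+2\zeta NnK\le(\gamma+O(\eps))\OPT.
\]
By Markov's inequality, the best of $O(\eps^{-1}\log n)$ scans meets such a bound
with high probability. Rescale $\eps$.
\end{proof}

\section{Exact quotas: selecting clients independently of the scan}\label{sec:quota}
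We now give all clients a common penalty $\lambda$, called the \emph{price}, and
use $q=4/3$ and $K=1.65\lambda$. Star $k$ is \emph{hit} if $R_k<K$. A client is
\emph{selected} if one of its stars is hit. Thus $j$ is unselected with
probability $e^{-A_j}$, where
\[
 A_j=K^q\sum_{k:\,j\in J_k}t_k.
\]
Every star that opens is hit. If a star is hit and does not open, then $D_k<K$,
and its clients have a backup by Lemma~\ref{lem:distance}. The next lemma says
that it is affordable to serve precisely the selected clients.

\begin{lemma}[Selection inequality]\label{lem:selection}
Suppose all stars of $j$ have $c_k\le\lambda$. For any rates, there is a bid
$m\le\lambda$ such that
\[
 \E\bigl[b_j\one_{j\text{ selected}}+\Pi\bigr]+\tfrac32\lambda e^{-A_j}\le\tfrac32m.
\]
\end{lemma}

Appendix~\ref{app:selection} derives this from Theorem~\ref{thm:certificate}. The
loss from $\gamma$ to $3/2$ occurs only here. An unselected client is charged as
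an outlier even in runs where it has a cheap backup.

\paragraph{Prepaying expensive stars.}
Fix a sufficiently small constant $\eta>0$. The case $\OPT=0$ is recognized
directly. Otherwise guess $\Omega$ with $\OPT\le\Omega\le2\OPT$, and put
$\delta=\eta\Omega/n$ and $\Delta=\eta^5\Omega$.

Fix an optimum and measure it in the shifted costs. Guess its stars' facilities
whenever the star costs more than $\Delta$, and guess its connections of cost
more than $\Delta$. There are $O(\eta^{-5})$ of each. Pay for the guessed
facilities and set their opening costs to zero. Pay for the guessed connections,
remove their clients, and lower the quota accordingly. Split the remaining
clients of the guessed facilities into singleton stars. The rest of the optimum
now consists of stars of cost at most $\Delta$. Denote its cost by $\OPT'$. The
prepaid amount plus $\OPT'$ is at most $\OPT+\eta\Omega$.

Call a star \emph{admissible} if it costs at most $\Delta$ after its connection
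costs are rounded down to multiples of $\Delta/n$. Admissible stars cost at most
$2\Delta$, and deleting clients preserves admissibility. Discard the clients that
lie in no admissible star, since the optimum does not serve them. Let $z$ be the
number of remaining clients that may be left unserved. If $z=0$, apply
Theorem~\ref{thm:full}. Assume from now on that $z\ge1$.

Let $\mathrm{LP}(\lambda)$ be~\eqref{eq:lp} over admissible stars with all
penalties equal to $\lambda$. Its value is at most $\OPT'+\lambda z$. Its dual is
\[
 \max\sum_jv_j\quad\text{subject to}\quad v_j\le\lambda,\qquad
 \sum_{j\in\sigma}v_j\le\operatorname{cost}(\sigma)
 \quad(\sigma\text{ admissible}).
\]

\paragraph{Plans.}
Put $\zeta=\eta/(120n^3)$. A \emph{plan} consists of a price
$\lambda\in[\delta,n\Omega]$, an optimal solution of $\mathrm{LP}(\lambda)$, and
$(3/2,\zeta)$-calibrated rates. Its list has $N\le6n$ stars. The list may contain
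stars of weight zero, provided that some optimal solution uses them. Define
\[
 U=\sum_je^{-A_j},\qquad \Theta=\lambda(z-U).
\]
Thus $U$ is the expected number of unselected clients, and $\Theta$ is the value
of the expected surplus over the quota.

Let $v$ be an optimal dual solution. Every listed star is tight, so
$\sum_{j\in J_k}v_j\le2\Delta$. Comparing its constraint with that of the star
without $j$ gives $c_{i_kj}\le v_j\le\lambda$. In particular,
Lemma~\ref{lem:selection} applies to every client. If $v_j<\lambda$, then $Y_j=1$.

\begin{lemma}[Clients below the price]\label{lem:below}
In any plan, a client with $v_j<\lambda$ has $\lambda e^{-A_j}\le0.9v_j$. If
$v_j\le\eta\lambda$, then $\lambda e^{-A_j}\le\eta^2v_j$.
\end{lemma}
\begin{proof}
In expectation, at least $3/2-N\zeta\ge1.45$ stars of $j$ open. Each opening is a
hit, so $A_j\ge1.45$. Moreover, at least $0.45$ of these expected openings are
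not the first, and they occur with $D_k\le2v_j$. Hence
$\sum_kt_k(2v_j)^q\ge0.45$. With $\nu=\lambda/v_j$, this gives
$A_j\ge0.45(0.825\nu)^{4/3}\ge\nu^{4/3}/3$.

For $\nu\le3.8$ we have $\nu e^{-1.45}<0.9$. For $\nu\ge3.8$, the function
$\nu\exp(-\nu^{4/3}/3)$ is decreasing and below $0.6$. It is at most $\eta^2$ for
$\nu\ge1/\eta$ when $\eta$ is small.
\end{proof}

\begin{lemma}[Finding the price]\label{lem:price}
In polynomial time and with high probability, one can find a plan with
$2\eta\Omega\le\Theta\le4\eta\Omega$.
\end{lemma}

The proof is in Appendix~\ref{app:price}. The surplus is small enough to pay for,
and the next lemma shows that it is large enough to absorb the fluctuations.

\begin{lemma}[Meeting the quota]\label{lem:concentration}
For such a plan, at most $z$ clients are unselected with probability at least
$1-60\eta$.
\end{lemma}
\begin{proof}
Let
\[
 \Gamma=\sum_{j:\,v_j<\lambda}v_j+\lambda\sum_{j:\,v_j=\lambda}(1-e^{-A_j}).
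\]
Duality gives $\sum_jv_j\le\OPT'+\lambda z$. Together with
Lemma~\ref{lem:below}, this yields
\[
 \Gamma\le\OPT'+\Theta+\lambda\sum_{j:\,v_j<\lambda}e^{-A_j}
 \le(1+5\eta)\Omega+0.9\,\Gamma.
\]
Hence $\Gamma\le20\Omega$.

Call a client \emph{small} if $v_j\le\eta\lambda$, and \emph{large} otherwise.
The expected number of unselected small clients is at most
$\eta^2\Gamma/\lambda$. By Markov's inequality, their number exceeds
$\eta\Omega/\lambda$ with probability at most $20\eta$.

Let $X$ count the unselected large clients. It is a function of the independent
hit events, whose probabilities satisfy $p_k\le t_kK^q$. Let $X_k$ count the
large clients of star $k$ for which no other star is hit. A star has at most
$2\Delta/(\eta\lambda)$ large clients. The Efron--Stein inequality therefore gives
\[
 \operatorname{Var}X\le\sum_kp_k(1-p_k)\,\E X_k^2
 \le\frac{2\Delta}{\eta\lambda}\sum_{j\text{ large}}A_je^{-A_j}
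 \le\frac{2\Delta}{\eta\lambda}\cdot\frac{\Gamma}{\eta\lambda}
 \le\frac{40\eta^3\Omega^2}{\lambda^2}.
\]
The third inequality uses $Ae^{-A}\le1-e^{-A}\le1$ and the definition of
$\Gamma$. By Chebyshev's inequality, $X>\E X+\eta\Omega/\lambda$ has probability at
most $40\eta$. Outside the two bad events, the number of unselected clients is at
most $U+2\eta\Omega/\lambda\le z$.
\end{proof}

\begin{theorem}\label{thm:quota}
Priority facility location with outliers has a randomized polynomial-time
$(3/2+\eps)$-approximation connecting exactly $p$ clients.
\end{theorem}
\begin{proof}
Work with the correct guesses and the plan from Lemma~\ref{lem:price}.
Subtracting~\eqref{eq:payment} from Lemma~\ref{lem:selection}, and using
$m\le\lambda$, gives
\[
 \E\bigl[b_j\one_{j\text{ selected}}\bigr]+\tfrac32\lambda e^{-A_j}
 \le\tfrac32\bigl(C_j+\lambda(1-Y_j)\bigr)+\zeta N\lambda.
\]
Sum over the clients and add the calibrated opening cost. The calibration errors
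total at most $\zeta N(n\lambda+2\Delta)\le\eta\Omega$. Since the LP value is at
most $\OPT'+\lambda z$, we obtain
\[
 \E\Bigl[f(S)+\sum_{j\text{ selected}}b_j\Bigr]
 \le\tfrac32(\OPT'+\lambda z)-\tfrac32\lambda U+\eta\Omega
 \le\tfrac32\OPT'+7\eta\Omega.
\]
Conditioning on the event of Lemma~\ref{lem:concentration} increases this bound
by a factor of at most $1/(1-60\eta)$. On that event enough clients are selected.
Connect the cheapest ones until the quota is met, and add the prepaid facilities
and connections. The conditional expected cost is at most $(3/2+O(\eta))\OPT$.

Repeat the scan $O(\eta^{-1}\log n)$ times for each guess. Return the cheapest
feasible solution found, with the solution that opens every facility as a
fallback. Markov's inequality gives the bound with high probability. Choose
$\eta$ proportional to $\eps$.
\end{proof}

Theorems~\ref{thm:full} and~\ref{thm:quota} prove Theorem~\ref{thm:results}.

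\appendix
\section{A proof of the selection inequality}\label{app:selection}
We prove Lemma~\ref{lem:selection}. Scale distances so that $\lambda=1$ and
$K=1.65$, and put $a_k=t_kK^{4/3}$. We must show that $\E W\le3m/2$, where
\[
 W=b_j\one_{j\text{ selected}}+\Pi+\tfrac32\one_{j\text{ unselected}}.
\]

\subsection{Elementary bounds and the bid}
For $x\ge0$ and $0\le r\le1$,
\begin{align}
 x\bigl(1-\min\{1,x/K\}^{4/3}\bigr)&\le K\cdot\tfrac47\bigl(\tfrac37\bigr)^{3/4}<\tfrac12,
 \label{eq:e1}\\
 (1-r)(2r)^{4/3}&\le\tfrac37\bigl(\tfrac87\bigr)^{4/3}<K^{4/3}/3.8,
 \label{eq:e2}\\
 3x(1-r)(2r)^{4/3}&\le(1+x-r)^{4/3}.\label{eq:e3}
\end{align}
The first two follow by differentiation. Their middle expressions are
$0.4994\ldots$ and $0.5120\ldots$, and $K^{4/3}=1.9497\ldots$. For the third, put
$w=1-r$. The AM--GM inequality gives $x+w\ge4(x^3w/27)^{1/4}$, and hence
$(x+w)^{4/3}\ge4^{4/3}xw^{1/3}/3$. Now use $wr^2\le4/27$.

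If $G(1)\le0.45$, take $m=1$. Otherwise choose $m<1$ with $G(m)=0.45m$. Put
$g=G/m$. By~\eqref{eq:e2}, every near star satisfies
\begin{equation}\label{eq:hitrate}
 a_k\ge3.8\,m^{-7/3}G_k.
\end{equation}

\subsection{The case $g\le0.38$}
Here $m=1$, so all stars of $j$ are near. A selected client has $b_j\le1+K$.
Apply Theorem~\ref{thm:certificate} with $B=1+K$, and put $x=\beta-1$.

Write $G_{>k}$ and $A_{>k}$ for the sums of $G_{k'}$ and $a_{k'}$ over the stars
of $j$ after $k$. The concave function $\frac12(1-e^{-3.8s})-s$ is nonnegative at
$0$ and at $0.38$. Thus~\eqref{eq:hitrate} gives
\begin{equation}\label{eq:suffix}
 G_{>k}\le\tfrac12\bigl(1-e^{-A_{>k}}\bigr).
\end{equation}

By Theorem~\ref{thm:certificate}, we may replace $W-1$ by $G_{>k}$ if $k$ is the
first star of $j$ to open, by $x$ if there is a hit but no opening, and by $1/2$
if there is no hit. Number the stars of $j$ consecutively. Let $Z_k$ be the
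expectation of this upper bound, given that no star of $j$ before $k$ is hit.
After the last star, $Z=1/2$. An earlier hit without an opening changes the
outcome only when there is no later hit. Therefore
\[
 Z_k=(1-e^{-\ell_k})G_{>k}+e^{-\ell_k}Z_{k+1}
 +(e^{-\ell_k}-e^{-a_k})\bigl(x-\tfrac12\bigr)e^{-A_{>k}}.
\]
If $Z_{k+1}\le1/2$, then~\eqref{eq:suffix} implies
\[
 Z_k\le\tfrac12+e^{-A_{>k}}
 \Bigl[x(e^{-\ell_k}-e^{-a_k})-\tfrac12(1-e^{-a_k})\Bigr].
\]
The bracket is zero if $a_k=0$. Otherwise, concavity of $1-e^{-s}$ gives
$e^{-\ell_k}-e^{-a_k}\le(1-\ell_k/a_k)(1-e^{-a_k})$. Since $D_k^0\ge x$, we also
have $\ell_k/a_k\ge\min\{1,x/K\}^{4/3}$. By~\eqref{eq:e1}, the bracket is
nonpositive. Backward induction yields $Z_1\le1/2$, so $\E W\le3/2$.

\subsection{The case $0.38<g\le0.45$}
Now either $m=1$, or $m<1$ and $g=0.45$. We use three numerical facts.

\begin{lemma}\label{lem:numerics}
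Let $M(g)=g+\sup_{u\ge0}e^{-u}\bigl(u/(3g)-g\varphi(u)\bigr)_+$.
\begin{enumerate}[label=(\alph*)]
\item $M(g)\le0.482$ on $[0.38,0.45]$, and $M(0.45)\le0.466$.
\item Suppose $x>g\varphi(3gx)$ and $x\ge0$. Then $x>1/2$ if $g\ge0.38$, and
$x>3/4$ if $g=0.45$.
\item For $0<m\le1$, the quantity
$\bigl(\frac3{2m}-1-x\bigr)\exp(-1.71m^{-4/3})$ is less than $0.048$ at
$x=0.45$, and less than $0.031$ for $x\ge3/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The function $M$ is a supremum of convex functions of $g$, so it suffices to
check the endpoints. The tangent to the convex function $\varphi$ at $3/2$ gives
$\varphi(u)\ge0.16+1.44u$. With $\theta=1/(3g)-1.44g$, it follows that
$M(g)\le g+\theta\exp(-1-0.16g/\theta)$. This equals $0.4809\ldots$ at $g=0.38$ and
$0.4656\ldots$ at $g=0.45$.

(b) Since $\varphi(u)\ge1+u/2+u^2/6$, we have
$g\varphi(3gx)-x\ge g+\frac32g^2x+\frac32g^3x^2-x$. The right side increases in
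$g$. For $g\le0.45$ it decreases in $x$ on $[0,1]$. It is positive at
$(g,x)=(0.38,1/2)$ and at $(0.45,3/4)$.

(c) Write $1/m=1+w$, so that $m^{-4/3}\ge1+4w/3$, and put $\xi=3/(2m)-1-x$. If
$\xi>0$, the quantity is at most
\[
 \xi e^{-1.52\xi}\,e^{-1.71-1.52(x-1/2)}\le0.044\,e^{-1.52(x-1/2)}.\qedhere
\]
\end{proof}

Define
\[
 a=3.8g\,m^{-4/3},\qquad x_1=\frac a{3g},\qquad
 B=m(1+x_1)=m+\tfrac{3.8}{3}m^{-1/3}.
\]
Then $a\ge1.444$. The AM--GM inequality gives $B\ge4(3.8/9)^{3/4}>2.09$, and
$B>2.266$ when $m=1$. Split $W=W_1+W_2$, where
$W_2=(b_j-B)_+\one_{j\text{ selected}}$.

\paragraph{The truncated part.}
Condition as in Theorem~\ref{thm:certificate}, and put
$x=\beta/m-1\in[0,x_1]$. We claim that
\begin{equation}\label{eq:ratio}
 \ell_k\ge3xG_k/m\qquad\text{for every near }k.
\end{equation}
If $D_k^0\ge K$, this follows from~\eqref{eq:hitrate} and $x\le x_1$. If
$D_k^0<K$ and $x>0$, it follows from $D_k^0\ge\beta-c_k$ and~\eqref{eq:e3}.

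Put $u=3gx$ and $A'=\sum_{k\text{ near}}a_k$. Then $u\le\Lambda\le A'$ and
$A'\ge a$. Let $\chi=1$ if none of the stars of $j$ that are not near is hit, and
let $\chi=0$ otherwise. The client is unselected with conditional probability
$\chi e^{-A'}$, and it then pays $3/2$ in place of $\beta$. Hence~\eqref{eq:certificate}
gives
\begin{equation}\label{eq:truncated}
 \frac{\E W_1}{m}\le1+g+e^{-\Lambda}\bigl(x-g\varphi(u)\bigr)
 +\chi e^{-A'}\Bigl(\frac3{2m}-1-x\Bigr).
\end{equation}

We check that this is at most $3/2$. Suppose first that $x\le g\varphi(u)$. Since
$\Lambda\le A'$ and $\varphi\ge1$, the last two terms total at most
$e^{-A'}\bigl(3/(2m)-1-g\bigr)_+$. This is at most $1/2-g$ when $m=1$, and less
than $0.048$ when $m<1$ by Lemma~\ref{lem:numerics}(c).

Suppose next that $x>g\varphi(u)$. The first three terms total at most $1+M(g)$.
By parts (b) and (c) of the lemma, the last term is nonpositive when $m=1$ and
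less than $0.031$ when $m<1$. The respective totals are at most $1.482$ and
$1.497$.

\paragraph{The tail.}
Now condition only on the thresholds of stars that do not contain $j$. Consider
the run in which no star of $j$ opens, and let $\beta_0$ be the minimum of
$c_k+D_k$ over all stars of $j$ in that run. If any star of $j$ opens, then
$b_j\le1<B$. So $\beta_0\le B$ implies $W_2=0$, and we are done by the bound
on $W_1$.

Assume $\beta_0>B$. Under the finer conditioning used in~\eqref{eq:truncated},
either $\chi=0$, or the quiet run is the run just considered and $\beta=B>3/2$.
In both cases the last term of~\eqref{eq:truncated} is nonpositive. Thus
\[
 \E W_1\le m\bigl(1+M(g)\bigr).
\]

Let $\Lambda_0$ be the sum of $t_k\min\{D_k,K\}^{4/3}$ over all stars of $j$ in
the run where none of them opens. The argument for~\eqref{eq:ratio}, with
$x=x_1$, gives $\Lambda_0\ge a$. The client is selected without an opening with
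probability $e^{-\Lambda_0}-e^{-A_j}$. Put $\xi=(\beta_0-1)/K$ and
$\xi_1=(B-1)/K<\xi$. If $\xi\ge1$, that probability is zero. Otherwise
$\Lambda_0\ge\xi^{4/3}A_j$, because all $c_k\le1$, and so
\begin{align*}
 \E W_2&\le K(\xi-\xi_1)(A_j-\Lambda_0)e^{-\Lambda_0}\\
 &\le K(\xi-\xi_1)\bigl(\xi^{-4/3}-1\bigr)ae^{-a}
 \le\frac K4(1-\xi_1)\bigl(\xi_1^{-4/3}-1\bigr)ae^{-a}.
\end{align*}
The second step uses that $se^{-s}$ decreases for $s\ge1$. The third bounds the
convex function $\xi^{-4/3}-1$ by its chord on $[\xi_1,1]$.

If $m=1$, then $\xi_1\ge0.767$ and $ae^{-a}\le0.341$. This gives
$\E W_2\le0.014$ and $\E W\le1.496$. If $m<1$, then $\xi_1\ge0.66$, so the factor
in front of $ae^{-a}$ is at most $0.104$. Also
\[
 ae^{-a}/m=1.71^{-3/4}a^{7/4}e^{-a}\le0.31,
\]
with the maximum attained at $a=7/4$. This gives $\E W_2\le0.033m$ and
$\E W\le1.499m$. Lemma~\ref{lem:selection} follows. \qed

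\section{Finding the price and the rates}\label{app:price}
We prove Lemma~\ref{lem:price}. The target value of $\Theta$ is $3\eta\Omega$. We
stop as soon as we have a plan within $\eta\Omega$ of the target.

At $\lambda=\delta$, every plan has $\Theta\le n\delta=\eta\Omega$. At
$\lambda=n\Omega$, every client has $v_j\le2\Delta\le\eta\lambda$, since it lies in
an admissible singleton star. Lemma~\ref{lem:below} then gives $U\le1/2$. As
$z\ge1$, we have $\Theta\ge n\Omega/2>4\eta\Omega$. We therefore start with one
plan on each side of the target.

We make the two plans agree on one component at a time: first the price, then
the LP solution, and then $t_1,\dots,t_N$ in order. To treat a component, bisect
between its two values. At the midpoint, keep the earlier components, which the
plans share, and compute all later ones afresh with calibration error $\zeta/2$.
The new plan replaces the old plan on the same side of the target. After
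polynomially many steps the two values are exponentially close. We then overwrite
both by a common value and leave the later components unchanged. We check each
type of component.

\paragraph{The price.}
At each trial price, compute a basic optimal solution. The optimal value of
$\mathrm{LP}(\lambda)$ is a concave piecewise-linear function of $\lambda$. Each
breakpoint is the intersection of the objective lines of two vertices, so it has
polynomial bit length. A sufficiently short interval therefore contains at most
one breakpoint. The two solutions are then both optimal at a price in the
interval where their objective lines meet. Use that price as the common value.
Pass to the union of the two supports, giving each added star weight and rate
zero. The common list has $N\le6n$.

\paragraph{The LP solution.}
The midpoint of two optimal solutions is optimal. Every listed star is used by
one of the two solutions from the preceding stage.

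\paragraph{A rate.}
The plans share the price, the weights, and $t_1,\dots,t_{k-1}$, and both values
of $t_k$ satisfy the calibration condition at $k$. By monotonicity in
Lemma~\ref{lem:calibration}, so does every value between them. The conditions at
earlier stars do not involve $t_k$.

\paragraph{Overwriting.}
An overwrite changes one of $K$, the weights, or a rate by an exponentially small
amount. By the coupling in Lemma~\ref{lem:calibration}, each opening probability
changes by an exponentially small amount. The same holds for $\Theta$, which is
an explicit Lipschitz function of the price and the rates. There are at most
$N+2$ overwrites, so the calibration error stays below $\zeta$. No overwrite
moves a plan across the target, because both plans were more than $\eta\Omega$
away from it.

If the procedure never stopped, it would end with two identical plans on
opposite sides of the target. Hence it stops. It uses polynomially many
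calibrations, all of which succeed with high probability. \qed

\section{Implementation and bit complexity}\label{app:implementation}
Inputs are rationals in binary. The star LP is solved by the ellipsoid method.
Separating its dual requires, for each facility, a star maximizing
$\sum_{j\in J}(v_j-c_{ij})$. Over all stars this is immediate. Over admissible
stars it is a knapsack problem with integer capacity at most $n$, which dynamic
programming solves exactly.

In both algorithms $K/\delta$ and $1/\zeta$ are polynomially bounded, so
calibration takes polynomial time. The thresholds need not be generated, since
each step only requires a coin with probability $1-\exp(-t_k\min\{D_k,K\}^q)$.
Hits and bids are used only in the analysis. Evaluating the coin probabilities
and $\Theta$ to polynomially many bits introduces exponentially small errors.

The value $\Omega$ ranges over polynomially many powers of two. The prepaid
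facilities and connections have $(n+|\mathcal F|)^{O(\eta^{-5})}$ choices, where
$\mathcal F$ is the set of facilities. Each branch has a polynomial number of
steps whether or not its guesses are correct.

\end{document}
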